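# On the Bonnet problem for compact embedded surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a compact embedded surface in Euclidean 3-space is determined among embedded surfaces, up to similarity, by its conformal structure and its mean curvature half-density. Together with its hyperbolic version, this settles the global Bonnet problem for embedded surfaces: in no genus is there a pair of compact embedded Bonnet mates in $\mathbb R^3$ or $\mathbb H^3$. A compact embedded surface has no immersed Bonnet mate in its regular homotopy class either.

## Introduction

Bonnet [6] asked whether a surface is determined by its metric and its mean curvature. Locally it need not be, since every surface of constant mean curvature (CMC) belongs to an associated family of isometric CMC surfaces. Two non-congruent immersions with the same metric and the same mean curvature function are called a Bonnet pair, and each is a Bonnet mate of the other. Lawson and Tribuzy [20] proved that a compact surface with non-constant mean curvature has at most one mate, and that a sphere has none. The existence of compact pairs became known as the global Bonnet problem. Kamberov, Pedit and Pinkall [18] described Bonnet pairs in terms of isothermic surfaces, and several classes of compact surfaces were shown to have no mate, see Jensen, Musso and Nicolodi [16]. Finally Bobenko, Hoffmann and Sageman-Furnas [5] constructed Bonnet pairs of immersed tori. To our knowledge it has remained open whether a compact Bonnet pair can be embedded.

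The theory of CMC surfaces has a parallel history. Spheres are round by Hopf's theorem, Wente [27] found immersed tori, and Alexandrov [1] showed that embeddedness leaves only the round sphere. In the 3-sphere, Kilian and Schmidt [19] approached the conjectures of Lawson and of Pinkall and Sterling [24] by asking how Alexandrov embeddedness restricts spectral data. These conjectures were proved by Brendle [8] and by Andrews and Li [3]. The spectral approach was completed by Hauswirth, Kilian and Schmidt [12], and Zhao [29] recently gave a spinorial proof of Lawson's conjecture. For the Bonnet problem, the counterpart of Alexandrov's theorem has been missing.

Every surface, of any genus, comes with a spectral problem. It is described by a spinor in the kernel of a Dirac operator, whose potential is the mean curvature half-density $H|df|$. This leads to a stronger form of Bonnet's question, see Kamberov [17]: is a surface determined up to similarity by its conformal structure and its mean curvature half-density? For immersions the answer is negative even in genus zero, as the Dirac spheres of Richter [25] show.

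Our tools come from Witten's proof [28] of the positive mass theorem and its hyperbolic version, see Andersson and Dahl [2]. The boundary term in Witten's identity was exploited by Herzlich [13] on exterior domains, and by Hijazi, Montiel and Zhang [15] on compact domains, where it gives a proof of Alexandrov's theorem. For mean convex boundaries, rigidity theorems which exclude Bonnet mates are due to Hang and Wang [11] and to Hijazi and Montiel [14], who also use the conformal covariance of the boundary Dirac operator. Both sides of an embedded surface play a role in the eigenvalue estimate of Choi and Wang [9]. Gluing a compact manifold to an exterior region goes back to Shi and Tam [26] and Miao [22]. In fact, once the inside of one surface is glued to the outside of the other, the isometric Euclidean case of Theorem 4.1 below can also be deduced from the rigidity part of the positive mass theorem with corners [21, 22, 26]. We have not seen this consequence recorded. That theorem does not apply when the two metrics are only conformal, or when the second surface is only immersed.

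In this paper we determine what embeddedness means for the Dirac operator of a compact surface in $\mathbb R^3$ or $\mathbb H^3$, with no assumption on the genus or on the sign of the mean curvature. After the preparations in Sections 1 and 2, we show in Theorem 3.1 that its kernel is as small as possible. In Proposition 3.3 we couple the Dirac equations inside one surface and outside another through a conformal diffeomorphism. This gives Theorem 4.1: if the mean curvature half-density of an Alexandrov embedded surface in $\mathbb R^3$ is nowhere smaller than that of a conformally equivalent embedded surface, then the two surfaces are similar. The non-existence of embedded compact Bonnet pairs is Corollary 4.2. In Theorem 4.3 only one surface is embedded, and the other is any regularly homotopic immersion. Theorem 4.4 makes the rigidity quantitative, by bounding the $L^2$-distance of the second fundamental forms linearly by that of the mean curvatures. The rigidity fails in $\mathbb S^3$, as Example 4.5 shows. We do not decide whether an embedded surface can have a self-intersecting Bonnet mate in a different regular homotopy class.

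## 1. Spinors on surfaces

This section fixes notation and recalls the two identities on which the paper rests: the conformal covariance of the Dirac operator, and Witten's identity with boundary term. For the standard facts of spin geometry we refer to [4, 7].

Throughout, $M$ is a compact connected orientable surface without boundary, and immersions are smooth. For $\kappa\geq0$ let $Q$ be the simply connected 3-dimensional space form of curvature $-\kappa^2$. For $\kappa>0$, a *similarity* of $Q$ means an isometry. Similarities may reverse the orientation.

### 1.1. The Dirac operator of an immersion

The spinor bundle $S$ of a Riemannian spin 3-manifold is a Hermitian bundle of rank two, with connection $\nabla$ and Dirac operator $D$. Clifford multiplication is skew-Hermitian and satisfies $Y\cdot Y\cdot=-|Y|^2$. We normalize it by $e_1\cdot e_2\cdot e_3\cdot=-1$ for positive orthonormal frames. Set
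$$
\hat\nabla_Y=\nabla_Y+\tfrac{i\kappa}{2}\,Y\cdot\,,\qquad \hat D=\sum_{a=1}^3e_a\cdot\hat\nabla_{e_a}=D-\tfrac{3i\kappa}{2}.
$$
If the curvature is $-\kappa^2$, then $\hat\nabla$ is flat. Its parallel sections are called **Killing spinors**. On $Q$ they form a complex vector space of dimension two.

Let $f:M\to Q$ be an immersion with unit normal $\nu$, and orient $M$ by $\nu$. We write $A=\nabla\nu$ and $H=\frac12\operatorname{tr}A$, so that round spheres with the outward normal have $H>0$. The immersion induces a spin structure on $M$. The restriction of $S$ is the corresponding spinor bundle of $M$, with Clifford multiplication and connection
$$
Y\bullet\varphi=\nu\cdot Y\cdot\varphi,\qquad \nabla^M_Y=\nabla_Y-\tfrac12AY\bullet\,.
$$
Multiplication by $\nu$ is intrinsic, because $\nu\cdot=e_1\bullet e_2\bullet$. The endomorphism $i\nu\cdot$ is Hermitian with eigenvalues $\pm1$. Along $M$ we therefore have
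$$
\hat\nabla_Y=\nabla_Y^M+\tfrac12AY\bullet-\tfrac{i\kappa}{2}\,\nu\cdot Y\bullet\,. \tag{1.1}
$$
Let $D_M$ be the intrinsic Dirac operator of $M$. The **Dirac operator of $f$** is
$$
\mathcal D=\sum_{j=1}^2e_j\bullet\hat\nabla_{e_j}=D_M-H-i\kappa\,\nu\cdot\,. \tag{1.2}
$$
It is elliptic and formally self-adjoint, and it annihilates the restrictions of Killing spinors. The right hand sides of (1.1) and (1.2) make sense for every spin structure on $M$, and we use them as definitions when the spin structure is not the induced one. The real quadratic form
$$
q(\varphi)=\int_M\langle\mathcal D\varphi,\varphi\rangle
$$
extends continuously to the Sobolev space $H^{1/2}$, and hence to the traces of spinors of class $H^1$.

The spin structure induced on the oriented surface $M$ depends only on the homotopy class of $df$ as an injective bundle map. So it does not change under regular homotopies. Nor does it change when $f$ is composed with a point reflection of $Q\cong\mathbb R^3$, since rotating the tangent planes joins $df$ to $-df$.

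### 1.2. Conformal immersions

Let $\tilde f:M\to Q$ be a second immersion, with
$$
|d\tilde f|=\rho\,|df|
$$
for a positive function $\rho$. All objects belonging to $\tilde f$ carry a tilde. After composing $\tilde f$ with a point reflection, and transporting $\tilde\nu$ along, we may assume that $\nu$ and $\tilde\nu$ induce the same orientation of $M$. This changes neither $\tilde A$ nor $\tilde H$, and we shall always do it.

Fix one spin structure on $M$ for both immersions. The spinor bundles of conformal metrics are isometrically identified, and $\tilde D_M(\rho^{-1/2}\varphi)=\rho^{-3/2}D_M\varphi$. Hence
$$
\rho^{3/2}\,\tilde{\mathcal D}\,\rho^{-1/2}=\mathcal D+B,\qquad B=H-\rho\tilde H+\kappa(1-\rho)\,i\nu\cdot\,. \tag{1.3}
$$
As the area elements differ by the factor $\rho^2$, this implies
$$
\tilde q(\rho^{-1/2}\varphi)=q(\varphi)+\int_M\langle B\varphi,\varphi\rangle. \tag{1.4}
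$$
Integrals over $M$ are taken with the area element of $f$ from now on.

**Lemma 1.1.** *Suppose that $B=0$. Suppose also that there is a spinor $\varphi\neq0$ on $M$ which is parallel for the connection (1.1) of $f$, such that $\rho^{-1/2}\varphi$ is parallel for the connection (1.1) of $\tilde f$. Then $\tilde f=T\circ f$ for a similarity $T$ of $Q$.*

*Proof.* If $\kappa>0$, then $B=0$ forces $\rho=1$. If $\kappa=0$, both connections are metric, so $|\varphi|$ and $\rho^{-1/2}|\varphi|$ are constant. Thus $\rho$ is constant, and after scaling $\tilde f$ we again have $\rho=1$.

Subtracting the two versions of (1.1) now gives $(AY-\tilde AY)\bullet\varphi=0$ for all $Y$. Since $\varphi$ has no zeros, $A=\tilde A$. Two immersions of a connected surface with the same first and second fundamental forms differ by an isometry of $Q$. ∎

### 1.3. Sides and the energy identity

The **exterior** of an embedding $f:M\to Q$ is the closure of the unbounded component of $Q\setminus f(M)$.

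**Definition 1.2.** An immersion $f:M\to Q$ is **Alexandrov embedded** if it extends to an immersion of a compact connected 3-manifold $N$ with $\partial N=M$. A **side** of $f$ is either such a manifold $N$, with the metric and orientation induced from $Q$, or the exterior of $f$ in case $f$ is an embedding.

In contrast to the one-sided Alexandrov embeddings of [19], no sign is imposed on $H$. An embedded surface has a compact side and an exterior side.

**Lemma 1.3.** *Let $N$ be a side of $f$, with an arbitrary spin structure, and give $M$ the spin structure induced from $N$. Let $\Psi$ be a spinor on $N$ which is locally of class $H^1$ up to the boundary, and which is a Killing spinor outside a compact set. Then*
$$
\int_N\bigl(|\hat\nabla\Psi|^2-|\hat D\Psi|^2\bigr)=\pm\, q(\Psi|_M), \tag{1.5}
$$
*with the upper sign if $\nu$ points out of $N$, and the lower sign if $\nu$ points into $N$.*

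*Proof.* By approximation we may assume that $\Psi$ is smooth. Let first $N$ be any compact spin manifold of curvature $-\kappa^2$, with outward normal $n$. The Lichnerowicz formula $D^2=\nabla^*\nabla-\frac32\kappa^2$ gives
$$
\int_N\bigl(|\nabla\Psi|^2-|D\Psi|^2-\tfrac32\kappa^2|\Psi|^2\bigr)=\int_{\partial N}\langle\nabla_n\Psi+n\cdot D\Psi,\Psi\rangle .
$$
Expanding the squares shows
$$
|\hat\nabla\Psi|^2-|\hat D\Psi|^2=|\nabla\Psi|^2-|D\Psi|^2-\tfrac32\kappa^2|\Psi|^2-2\kappa\operatorname{Re}\langle iD\Psi,\Psi\rangle ,
$$
and $2\operatorname{Re}\langle iD\Psi,\Psi\rangle$ is the divergence of $\sum_a\langle ie_a\cdot\Psi,\Psi\rangle e_a$. So the left hand side of (1.5) equals
$$
\int_{\partial N}\sum_{j=1}^2\langle n\cdot e_j\cdot\hat\nabla_{e_j}\Psi,\Psi\rangle ,
$$
where $e_1,e_2$ are tangent to $\partial N$. By (1.2) this is $\pm q(\Psi|_M)$ for $n=\pm\nu$.

If $N$ is an exterior, apply this formula to its intersection with a large ball. The outer boundary contributes nothing, since $\hat\nabla\Psi$ vanishes there. ∎

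## 2. Dirac operators on manifolds with standard ends

In this section we solve the Dirac equation on the manifolds which arise by gluing two sides. The argument is Witten's, except that we only count dimensions. This allows for an arbitrary perturbation of order zero.

Let $X$ be a connected spin 3-manifold without boundary, with a Lipschitz metric which is smooth up to both sides of a compact surface. Assume that outside a compact set, $X$ consists of $m\geq1$ ends, each isometric to the complement of a ball in $Q$. In Lipschitz orthonormal frames, $D$ is an elliptic operator with Lipschitz principal coefficients and bounded coefficients of order zero. It is symmetric on compactly supported spinors of class $H^1$. The local $H^1$-estimate holds by freezing the coefficients, and weak $L^2$-solutions are locally of class $H^1$ by Friedrichs' lemma [10].

Choose a smooth function $\chi$ which is supported in the ends and equals $1$ near infinity. Choose a compact connected domain $X_0$ whose interior contains the support of $1-\chi$. Let $\mathcal H$ be the completion of the compactly supported spinors of class $H^1$ in the norm
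$$
\|\Psi\|_{\mathcal H}^2=\int_X\bigl(|\nabla\Psi|^2+\kappa^2|\Psi|^2\bigr)+\int_{X_0}|\Psi|^2 .
$$
By the Poincaré inequality its elements are locally of class $H^1$. The ends are simply connected, so the Killing spinors $\zeta$ on their union form a space of dimension $2m$. We denote by $\mathcal H^+$ the space of all spinors $\chi\zeta+\Xi$ with $\Xi\in\mathcal H$.

**Lemma 2.1.**

1. *The operator $\hat D:\mathcal H\to L^2(X)$ is Fredholm, and its index is non-negative.*
2. *For $X=Q$ it is an isomorphism.*
3. *For every bounded endomorphism $Z$ of $S$ with compact support, the kernel of $\hat D+Z$ in $\mathcal H^+$ has dimension at least $2m$.*

*Proof.* Let $\Psi$ have compact support. The symmetry of $D$ and the Lichnerowicz formula on the ends give
$$
\|(D\pm\tfrac{3i\kappa}{2})\Psi\|^2=\|D\Psi\|^2+\tfrac94\kappa^2\|\Psi\|^2,\qquad
\|\nabla(\chi\Psi)\|^2=\|D(\chi\Psi)\|^2+\tfrac32\kappa^2\|\chi\Psi\|^2, \tag{2.1}
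$$
where the norms are those of $L^2(X)$. Together with the local estimate for $(1-\chi)\Psi$ we obtain
$$
\|\Psi\|_{\mathcal H}\leq c\,\bigl(\|(D\pm\tfrac{3i\kappa}{2})\Psi\|+\|\Psi\|_{L^2(X_0)}\bigr). \tag{2.2}
$$
This extends to all of $\mathcal H$. The restriction $\mathcal H\to L^2(X_0)$ is compact, so $\hat D$ has a finite dimensional kernel and a closed range.

Let $\Theta\in L^2(X)$ be orthogonal to the range. Then $(D+\frac{3i\kappa}2)\Theta=0$ weakly, so $\Theta$ is locally of class $H^1$. Take cutoff functions $\eta_R$ which exhaust $X$, with $|\nabla\eta_R|\leq1$. Then
$$
(D+\tfrac{3i\kappa}2)(\eta_R\Theta)=\nabla\eta_R\cdot\Theta\longrightarrow0\quad\text{in }L^2(X).
$$
By (2.2) the spinors $\eta_R\Theta$ form a Cauchy sequence in $\mathcal H$, and so $\Theta\in\mathcal H$. If $\kappa>0$, the first identity in (2.1) shows that $\Theta=0$ and that $\hat D$ is injective. If $\kappa=0$, we have shown that the cokernel is contained in the kernel. This proves (1).

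For $X=\mathbb R^3$ we have $\|D\Psi\|=\|\nabla\Psi\|\geq c\|\Psi\|_{L^6}$ on $\mathcal H$. So kernel and cokernel vanish in this case as well, which proves (2).

By (2), no non-zero Killing spinor of $Q$ belongs to $\mathcal H(Q)$. Hence $\chi\zeta\in\mathcal H$ only for $\zeta=0$, and $\mathcal H$ has codimension $2m$ in $\mathcal H^+$. Since $\hat D(\chi\zeta)$ has compact support and $Z:\mathcal H\to L^2(X)$ is compact, the operator $\hat D+Z:\mathcal H^+\to L^2(X)$ is Fredholm of index at least $2m$. ∎

Both sides of (1.5) are continuous under convergence in $\mathcal H$. So whenever a side $N$ is part of $X$, the identity (1.5) holds for the restrictions of all elements of $\mathcal H^+$.

## 3. The Dirac operator of an embedded surface

The form $q$ is non-negative on the boundary values of solutions of $\hat D\Psi=0$ inside a surface, and non-positive on the boundary values of solutions outside. We use this first for the two sides of one surface, and then for sides of two different surfaces.

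### 3.1. The kernel

**Theorem 3.1.** *Let $f:M\to Q$ be an embedding, and give $M$ the induced spin structure. Then every solution of $\mathcal D\varphi=0$ is the restriction of a Killing spinor of $Q$.*

*Proof.* By the first expression in (1.2), the kernel does not depend on the choice of normal. Let $N$ be the compact side and $E$ the exterior, and let $\nu$ point into $E$.

Extend $\varphi$ to a smooth spinor $\Phi_0$ on $N$. By Lemma 2.1 (2) there is $\Xi\in\mathcal H(Q)$ with
$$
\hat D\,\Xi=-\hat D\Phi_0\ \text{ on }N,\qquad \hat D\,\Xi=0\ \text{ on }E.
$$
Put $\Phi=\Phi_0+\Xi$ on $N$, and let $\xi$ be the trace of $\Xi$ on $M$. Then $\hat D\Phi=0$, and the trace of $\Phi$ is $\varphi+\xi$. Adding the identities (1.5) for the two sides gives
$$
\int_N|\hat\nabla\Phi|^2+\int_E|\hat\nabla\Xi|^2=q(\varphi+\xi)-q(\xi).
$$
The right hand side vanishes, because $\mathcal D$ is self-adjoint and $\mathcal D\varphi=0$. Thus $\Phi$ is a Killing spinor on $N$, and $\Xi$ is a Killing spinor on $E$. Both sides are connected, so both spinors are restrictions of Killing spinors of $Q$. The difference of these restricts to $\varphi$. ∎

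For $\kappa=0$ the theorem has a simple form in terms of quaternions. Identify $\mathbb R^3$ with the imaginary quaternions, which act on quaternion-valued spinors by left multiplication. Since $\nu e_1=e_2$ and $\nu e_2=-e_1$, we have
$$
(df\wedge d\varphi)(e_1,e_2)=e_1\partial_2\varphi-e_2\partial_1\varphi=-\mathcal D\varphi .
$$
Recall that a Christoffel dual of $f$ is a non-constant map $f^*$ into $\mathbb R^3$ with $df\wedge df^*=0$.

**Corollary 3.2.** *If $f:M\to\mathbb R^3$ is an embedding, then every quaternion-valued function $\varphi$ on $M$ with $df\wedge d\varphi=0$ is constant. In particular, no compact embedded surface has a globally defined Christoffel dual.* ∎

This contains Alexandrov's theorem. If $H$ is constant, then $\varphi=\nu-Hf$ has the symmetric trace-free differential $A-H$, so it solves $df\wedge d\varphi=0$. It is constant only for round spheres.

### 3.2. Gluing two surfaces

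Now let $f$ be an immersion with a side $N$, and let $\nu$ point out of $N$. Let $\tilde f$ be an embedding with exterior $\tilde E$, and let $\tilde\nu$ point into $\tilde E$. Assume that $|d\tilde f|=\rho|df|$, and define $B$ by (1.3). Set $m=1$ if $N$ is compact, and $m=2$ otherwise.

**Proposition 3.3.** *There are spin structures on $N$ and on $\tilde E$ which induce the same spin structure on $M$, and a vector space $V$ of dimension at least $2m$ of pairs $(\Phi,\Psi)$ of spinors on $N$ and $\tilde E$, with the following properties. The spinors are locally of class $H^1$, they satisfy $\Psi=\rho^{-1/2}\Phi$ on $M$, and*
$$
\int_N|\hat\nabla\Phi|^2+\int_{\tilde E}|\hat\nabla\Psi|^2+\int_M\langle B\Phi,\Phi\rangle=0. \tag{3.1}
$$

*Proof.* Extend $\rho$ to a smooth positive function on $N$ which equals $1$ outside a compact set, and multiply the metric of $N$ by $\rho^2$. The boundaries of $N$ and $\tilde E$ are then isometric. Gluing them along $M$ by means of normal collars gives a manifold
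$$
X=N\cup_M\tilde E
$$
with a Lipschitz metric and $m$ standard ends. It is oriented, because $\nu$ and $\tilde\nu$ induce the same orientation of $M$. Every oriented 3-manifold admits a spin structure. We choose one on $X$, and restrict it to $N$ and $\tilde E$. These restrictions need not be the spin structures induced from $Q$.

Let $\hat D_X$ be the operator of Section 2, and let $\hat D_N$ be the operator of the original metric on $N$. Define
$$
P\Psi=\begin{cases}\rho^{-3/2}\,\hat D_N\bigl(\rho^{1/2}\Psi\bigr)&\text{on }N,\\[2pt] \hat D_X\Psi&\text{on }\tilde E.\end{cases}
$$
On $N$, both $P$ and $\hat D_X$ have the principal symbol of $\rho^{-1}\hat D_N$, and they coincide outside a compact set. Hence $P-\hat D_X$ is a bounded endomorphism with compact support. By Lemma 2.1 (3), the kernel of $P$ in $\mathcal H^+$ has dimension at least $2m$.

For $\Psi$ in this kernel, put $\Phi=\rho^{1/2}\Psi|_N$. Then $\hat D_N\Phi=0$ on $N$ and $\hat D\Psi=0$ on $\tilde E$. We apply (1.5) to both sides with their original metrics, and then use (1.4):
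$$
\int_N|\hat\nabla\Phi|^2+\int_{\tilde E}|\hat\nabla\Psi|^2=q(\Phi|_M)-\tilde q(\rho^{-1/2}\Phi|_M)=-\int_M\langle B\Phi,\Phi\rangle .
$$
So the pairs $(\Phi,\Psi|_{\tilde E})$ form the required space. ∎

The weight $\rho^{1/2}$ is the one for which the two boundary Dirac operators cancel. The conformally covariant weight in dimension three would be $\rho$, and this is why the perturbation $Z$ was needed in Lemma 2.1.

## 4. Rigidity of compact embedded surfaces

We now draw the geometric conclusions. We first compare two surfaces which both have a side, and deduce that embedded compact Bonnet pairs do not exist. We then allow the second surface to be immersed, and prove the quantitative version. We end with the 3-sphere.

For $\kappa=0$, condition (4.1) below says that $H|df|\geq\tilde H|d\tilde f|$. For isometric immersions and any $\kappa$, it says that $H\geq\tilde H$.

**Theorem 4.1.** *Let $f:M\to Q$ be an immersion with a side $N$, and let $\nu$ point out of $N$. Let $\tilde f:M\to Q$ be an embedding, and let $\tilde\nu$ point into its exterior. Suppose that $f$ and $\tilde f$ induce the same conformal structure, and that for both signs*
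$$
(H\pm\kappa)\,|df|\;\geq\;(\tilde H\pm\kappa)\,|d\tilde f|\qquad\text{on }M. \tag{4.1}
$$
*Then $N$ is compact, and $\tilde f=T\circ f$ for a similarity $T$ of $Q$.*

*Proof.* The eigenvalues of $B$ are $(H\pm\kappa)-\rho(\tilde H\pm\kappa)$. So (4.1) says that $B$ is positive semi-definite.

Let $V$ be the space of Proposition 3.3, and let $(\Phi,\Psi)\in V$. The three terms in (3.1) are non-negative, so all of them vanish. Thus $\Phi$ and $\Psi$ are Killing spinors on $N$ and $\tilde E$, and $B\Phi=0$ on $M$.

Since $N$ and $\tilde E$ are connected, the pair is determined by the value of $\Phi$ at any one point $p\in M$. Therefore $2m\leq\dim V\leq2$. This shows that $N$ is compact, and that the values $\Phi(p)$ fill the fibre of $S$ at every $p\in M$. Hence $B=0$, and Lemma 1.1 applies to $\varphi=\Phi|_M$ for any non-zero element of $V$. ∎

**Corollary 4.2.** *Let $\Sigma$ and $\tilde\Sigma$ be compact connected embedded surfaces, each with a choice of unit normal.*

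1. *If they lie in $\mathbb R^3$, then every conformal diffeomorphism $\Sigma\to\tilde\Sigma$ which preserves the mean curvature half-density is the restriction of a similarity.*
2. *If they both lie in $\mathbb R^3$ or both lie in $\mathbb H^3$, then every isometry $\Sigma\to\tilde\Sigma$ which preserves the mean curvature is the restriction of an ambient isometry.*

*In particular, there are no Bonnet pairs of compact embedded surfaces in $\mathbb R^3$ or $\mathbb H^3$.*

*Proof.* Let $f$ be the inclusion of $\Sigma$, and let $\tilde f$ be the given diffeomorphism. After reversing both normals if necessary, $\tilde\nu$ points into the exterior of $\tilde\Sigma$. Let $N$ be that side of $\Sigma$ out of which $\nu$ points. In both cases equality holds in (4.1), so Theorem 4.1 applies. ∎

In the next theorem the second surface may have arbitrary self-intersections.

**Theorem 4.3.** *Let $f:M\to Q$ be an embedding, and let $\tilde f:M\to Q$ be an immersion which is regularly homotopic to $f$ and induces the same conformal structure. Suppose that, for some choice of unit normals, equality holds in (4.1) for both signs. Then $\tilde f=T\circ f$ for a similarity $T$ of $Q$.*

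*In particular, if two compact surfaces in $\mathbb R^3$ or $\mathbb H^3$ form a Bonnet pair and are regularly homotopic, then neither of them is embedded.*

*Proof.* By Section 1.1 the two immersions induce the same spin structure, and by assumption $B=0$. Let $\tilde\varphi$ be the restriction along $\tilde f$ of a non-zero Killing spinor of $Q$. Then $\tilde{\mathcal D}\tilde\varphi=0$, and (1.3) shows that $\varphi=\rho^{1/2}\tilde\varphi$ solves $\mathcal D\varphi=0$. By Theorem 3.1, $\varphi$ is the restriction along $f$ of a Killing spinor. Now apply Lemma 1.1. ∎

The proof uses only that the induced spin structures agree. This is the case whenever $d\tilde f=\bar\lambda\,df\,\lambda$ for a nowhere vanishing quaternion-valued function $\lambda$ on $M$. It therefore holds for every pair which the construction of [18] produces from a single-valued isothermic surface. In particular, each of the two tori of such a pair, as in [5], must intersect itself. On the sphere there is only one spin structure, so an embedded sphere in $\mathbb R^3$ is determined by its conformal structure and its mean curvature half-density among all immersed spheres.

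The rigidity holds with a linear estimate, in which the second surface need not be close to the first.

**Theorem 4.4.** *For every embedding $f:M\to\mathbb R^3$ there is a constant $C$ with the following property. If $\tilde f:M\to\mathbb R^3$ is an embedding with the same induced metric, and both normals point outward, then*
$$
\int_M|A-\tilde A|^2\leq C\int_M(H-\tilde H)^2. \tag{4.2}
$$
*The same estimate holds for every isometric immersion $\tilde f$ which is regularly homotopic to $f$.*

*Proof.* All constants below depend only on $f$. Let $\sigma$ and $\tilde\sigma$ be the induced spin structures, and put $\delta=\|H-\tilde H\|_{L^2(M)}$.

Suppose first that $\sigma=\tilde\sigma$. This case includes the last statement of the theorem. By Theorem 3.1, the kernel of the elliptic operator $\mathcal D$ consists of the constant spinors. Hence there is a constant $c_0$ such that all spinors on $M$ satisfy
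$$
\|\nabla\varphi\|_{L^2(M)}\leq c_0\,\|\mathcal D\varphi\|_{L^2(M)},
$$
where $\nabla$ is the connection (1.1) of $f$. Let $\varphi$ be the restriction along $\tilde f$ of a constant spinor of unit length. By (1.1) and (1.2),
$$
\nabla_Y\varphi=\tfrac12(AY-\tilde AY)\bullet\varphi,\qquad \mathcal D\varphi=(\tilde H-H)\,\varphi .
$$
So (4.2) holds with $C=4c_0^2$.

Now suppose that $\tilde f$ is embedded and $\sigma\neq\tilde\sigma$. We claim that $\delta$ is bounded away from zero. Denote the compact sides by $N,\tilde N$ and the exteriors by $E,\tilde E$. The structure $\sigma$ cannot extend over both $\tilde N$ and $\tilde E$, for it would then be induced through $\tilde f$ by the unique spin structure of $\mathbb R^3$.

Assume that $\sigma$ does not extend over $\tilde E$, and apply Proposition 3.3 to $N$ and $\tilde E$. The resulting spin structure on $N$ does not induce $\sigma$, so it is not the standard one. Its spinor bundle is the standard one twisted by a non-trivial flat real line bundle, and has no non-zero parallel sections. The Poincaré inequality and the trace embedding $H^1(N)\to L^4(M)$ therefore give
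$$
\|\Phi\|^2_{L^4(M)}\leq c_1\int_N|\nabla\Phi|^2 .
$$
One constant $c_1$ serves for the finitely many non-standard spin structures of $N$. For $(\Phi,\Psi)\in V$, the identity (3.1) and Hölder's inequality yield
$$
\|\Phi\|^2_{L^4(M)}\leq c_1\int_M(\tilde H-H)|\Phi|^2\leq c_1\,\delta\,\|\Phi\|^2_{L^4(M)} .
$$
A non-zero element of $V$ has non-zero trace, since otherwise (3.1) would make both spinors parallel with vanishing boundary values. Hence $\delta\geq1/c_1$.

If instead $\sigma$ does not extend over $\tilde N$, apply Proposition 3.3 to $\tilde N$ and $E$. The same argument works, with the Poincaré and trace inequalities on the intersection of $E$ with a fixed large ball. This proves the claim.

Finally, the Gauss equation gives
$$
|\tilde A|^2=|A|^2+4\tilde H^2-4H^2\leq|A|^2+4H^2+8(H-\tilde H)^2 .
$$
Thus $\int_M|A-\tilde A|^2\leq c_2+16\,\delta^2$, and the lower bound on $\delta$ turns this into (4.2). ∎

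Like Alexandrov's theorem, these results depend on the ambient curvature being non-positive.

**Example 4.5.** Let $\gamma$ be a simple closed curve of length $L$ in the unit 2-sphere which bisects the area and is not a great circle. Its preimage under the Hopf fibration is an embedded flat torus in $\mathbb S^3$. By Pinkall [23] it is isometric to the quotient of the $(\theta,s)$-plane by the lattice generated by $(2\pi,0)$ and $(\pi,L/2)$, where $\theta$ runs along the fibres. For a suitable orientation its second fundamental form is
$$
2k(s)\,ds^2+2\,d\theta\,ds,
$$
where $k$ is the geodesic curvature of $\gamma$, and its mean curvature is $k(s)$.

The reflection $(\theta,s)\mapsto(-\theta,s)$ preserves the lattice, the metric and the mean curvature. It takes the second fundamental form to $2k\,ds^2-2\,d\theta\,ds$. As $k\not\equiv0$, this is neither the original form nor its negative. So the reflection is not the restriction of an isometry of $\mathbb S^3$, and Corollary 4.2 (2) fails in the 3-sphere.
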